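\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\cost}{\mathrm{cost}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}

\title{A Deterministic $1.28$-Approximation for Unrelated Machine\\ Weighted Completion Time Using Bipartite Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic $1.28$-approximation algorithm for minimizing total weighted completion time on unrelated machines. This improves on the ratio $1.36+\epsilon$ of Li, and on the ratio $1.3168+\epsilon$ that Tong and Xu later proved for Li's rounding procedure.

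Like Li, we divide the jobs into randomly shifted geometric classes and round the classes independently. Inside a class we drop every correlation requirement. A single bipartite matching is sampled, which preserves the \emph{number} of jobs in each prefix of each machine's Smith order, up to rounding to an adjacent integer. Jobs may then be positively correlated. We show that the resulting loss is bounded by a quadratic form whose average over the random shift is small.

The algorithm uses a linear program of polynomial size. In contrast to the proofs of the two previous ratios, the analysis needs no computer assistance.
\end{abstract}

\section{Introduction}

An instance of the unrelated machine weighted completion time problem consists of a set $J$ of $n$ jobs and a set $M$ of machines. Job $j$ has weight $w_j>0$ and takes time $p_{ij}\in(0,\infty]$ on machine $i$. We seek a non-preemptive schedule that minimizes the weighted sum of completion times. By Smith's rule \cite{Smi56}, each machine $i$ should process its jobs in non-increasing order of the \emph{Smith ratios} $w_j/p_{ij}$. A solution is thus an assignment $\phi:J\to M$, and its cost is
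\begin{equation}\label{equ:cost}
\sum_{i\in M}\Big(\sum_{j\in\phi^{-1}(i)}p_{ij}w_j+\sum_{\{j,j'\}\subseteq\phi^{-1}(i):\,j\ne j'}\min\{p_{ij}w_{j'},\,p_{ij'}w_j\}\Big).
\end{equation}

The problem is APX-hard \cite{HSW01}. For many years the best ratio was $1.5$, obtained by rounding a fractional assignment independently for each job \cite{SS02,SS99,Sku01}. Bansal, Srinivasan and Svensson \cite{BSS16} were the first to go below $1.5$, by making certain pairs of jobs strongly negatively correlated. Further work along this line gave the ratios $1.5-1/6000$ \cite{Li20}, $1.488$ \cite{IS20}, $1.45$ \cite{IL23} and $1.398$ \cite{Har24}. Harris, Li, Raju and Valieva \cite{HLRV26} report a numerically computed ratio of $1.387$. All of these algorithms also allow the weights to depend on the machine.

Li \cite{Li25} exploited the fact that the weights do not. He partitioned the jobs into classes that are common to all machines, and applied an iterative rounding procedure to each class. This gave the ratio $1.36+\epsilon$. Tong and Xu \cite{TX26} then analyzed the same procedure more tightly and obtained $1.3168+\epsilon$, which to our knowledge is the best ratio prior to this work. Both proofs are computer assisted.

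\subsection{Our Results}

We replace the iterative rounding procedure by a bipartite matching, and obtain a better ratio.

\begin{theorem}\label{thm:main}
The unrelated machine weighted completion time problem has a deterministic polynomial time $1.28$-approximation algorithm.
\end{theorem}

The algorithms above keep the jobs on a machine non-positively correlated, either pair by pair or, in the case of \cite{Li25}, between a job and a group of jobs. Ours has neither property. In exchange, it controls the number of jobs chosen from every prefix of a class, and not only from one initial group.

The result has two further features. First, the proof can be checked by hand: its numerical part evaluates a few elementary functions at a few points. Li \cite{Li25} asked for an analytical proof of a ratio close to his, and we give one for a different algorithm and a smaller ratio. Second, we round a linear program of polynomial size that is no stronger than the configuration LP. Hence the integrality gap of the configuration LP is also below $1.28$.

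\subsection{Overview of Our Algorithm and Analysis}

The outer structure of the algorithm is taken from \cite{Li25}. We exchange sizes and weights, so that job $j$ has the same size $p_j$ on all machines. We compute a fractional assignment $z$, partition the jobs into randomly shifted geometric size classes, and round the classes independently. A class consists of the jobs with sizes in an interval $[t,et)$, where $e$ is the base of the natural logarithm.

To round a class, each machine lists its fractional jobs of the class in Smith order and cuts the list into slots of one fractional job each. We then sample a matching of jobs to slots with the right marginals. Slots of this kind are due to Shmoys and Tardos \cite{ST93}, who list the jobs by size.

As in \cite{Li25}, it is enough to study one machine and one prefix of its Smith order, and what matters is the variance of the load of this prefix. Consider the jobs of one class in the prefix. Let $V=\sum_j z_{ij}p_j$ and $Q=\sum_j z_{ij}p_j^2$, with sums over these jobs. Independent rounding can have variance close to $Q$. If the jobs fit into the first slot, our variance is $Q-V^2$, which is at most $Q-\tau V+\tau^2/4$ for any $\tau$. With several slots, the matching may choose the larger jobs of all slots at the same time. Our main technical lemma shows that the bound still holds for $0\le\tau\le1.14t$, up to an error that is an explicit quadratic form in $z$.

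The error is largest for two jobs at opposite ends of a class, and for a fixed shift it is more than we can afford. However, jobs with such different sizes rarely share a class. After averaging over the shift, the error of a pair is bounded in terms of the probability that a certain random $2$-coloring separates the pair. A $2$-coloring separates at most half of all ordered pairs. This bounds the total error by $0.059L^2$, where $L$ is the expected load of the prefix.

For the remaining terms we use the method of Tong and Xu \cite{TX26}. They bound the saving of each class by an affine function whose slope depends on the scale of the class, and average the slopes over the shift. They compare the outcome with a lower bound on the LP cost that depends on a level $h$ (Lemma~\ref{lemma:level} below). Their slopes are given by a table with $232$ cells; for our algorithm a closed formula works. The new ingredients of this paper are the rounding of a class, the variance bound of Section~\ref{sec:variance}, and the averaging of its error term in Section~\ref{sec:error}.

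\subsection{Other Related Work}

Kalaitzis, Svensson and Tarnawski \cite{KST17} showed that the Shmoys--Tardos rounding, with jobs listed by size, gives a $(\frac{1+\sqrt2}{2}+\epsilon)$-approximation when all Smith ratios are equal. They used the configuration LP, which can be solved to any fixed relative accuracy \cite{SW13}. Feng, Hu and Li \cite{FHL26} recovered this ratio with a convex program based on water filling. Our way of obtaining a compact LP, with one constraint for each level in a geometric grid, follows their technique. Approximation schemes are known for identical machines \cite{SW00}, related machines \cite{CK01}, and a constant number of unrelated machines \cite{A99}.

\medskip
\noindent{\bf Organization}\ \ Section~\ref{sec:alg} presents a randomized version of the algorithm. Section~\ref{sec:variance} bounds the variance contributed by one class. Section~\ref{sec:ratio} averages this bound over the shift, derives the approximation ratio, and removes the randomness. Section~\ref{sec:discuss} lists open problems.

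\section{Matching-Based Rounding for Weighted Completion Time}\label{sec:alg}

We write $x_+:=\max\{x,0\}$. We assume that all finite input numbers are rational, and that every job has a finite processing time on some machine.

\subsection{Swapping Job Sizes and Weights}

Expression \eqref{equ:cost} is symmetric in sizes and weights. As observed in \cite{Li25}, we may therefore exchange the two without changing the cost of any assignment. From now on, job $j$ has a size $p_j>0$, and a weight $w_{ij}\in(0,\infty]$ on machine $i$. Let $p(f):=\sum_{j\in f}p_j$ for $f\subseteq J$, and let $p_{\min}:=\min_jp_j$.

Job $j$ is \emph{allowed} on $i$ if $w_{ij}<\infty$. For each machine $i$, we fix an order of its allowed jobs by non-increasing Smith ratio $w_{ij}/p_j$, and call it the \emph{Smith order} of $i$. Let $\calP_i$ be the family of non-empty prefixes of this order. For $P\in\calP_i$, let $\lambda_{iP}\ge0$ be the Smith ratio of the last job of $P$ minus that of the next job, where the latter is $0$ if there is no next job. For a set $f$ of allowed jobs, let $\cost_i(f)$ be the cost of scheduling $f$ on $i$ in Smith order. The following identity is the one used in \cite[Lemma 3.1]{Li25}.

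\begin{claim}\label{claim:prefix}
$\displaystyle \cost_i(f)=\sum_{P\in\calP_i}\frac{\lambda_{iP}}2\Big(p(f\cap P)^2+\sum_{j\in f\cap P}p_j^2\Big)$.
\end{claim}
\begin{proof}
Half of the expression in parentheses is the sum of $p_{j'}p_j$ over all $j',j\in f\cap P$ such that $j'$ equals or precedes $j$. The values $\lambda_{iP}$ of the prefixes containing $j$ add up to $w_{ij}/p_j$. So each such pair in $f$ contributes $w_{ij}p_{j'}$ to the right side, as it does to the left side.
\end{proof}

\subsection{A Compact LP Relaxation}

Our relaxation rests on the inequality behind the scale-dependent configuration bound of Tong and Xu.

\begin{lemma}[\cite{TX26}]\label{lemma:level}
For every $f\subseteq J$ and $h\ge0$, we have $p(f)^2\ge\sum_{j\in f}\big(2hp_j+(p_j-h)_+^2\big)-h^2$.
\end{lemma}
\begin{proof}
We have $\sum_{j\in f}(p_j-h)_+\le(p(f)-h)_+$. Hence $\sum_{j\in f}(p_j-h)_+^2\le(p(f)-h)^2$, and it remains to expand the square.
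\end{proof}

Let $H$ consist of $0$ and of all numbers $1.01^s\cdot p_{\min}/5$, $s\in\Z_{\ge0}$, that are at most $p(J)$. The LP has a variable $z_{ij}\ge0$ for the fraction of job $j$ on machine $i$, fixed to $0$ if $j$ is not allowed on $i$. It also has a variable $F_{iP}$ for the squared load of prefix $P$ on $i$.
\begin{align}
\min\quad&\sum_{i\in M}\sum_{P\in\calP_i}\frac{\lambda_{iP}}2\Big(F_{iP}+\sum_{j\in P}z_{ij}p_j^2\Big)\label{LP}\\
\text{s.t.}\quad&\sum_{i\in M}z_{ij}=1&&\forall j\in J,\label{LPC:job}\\
&F_{iP}\ge\sum_{j\in P}z_{ij}\big(2hp_j+(p_j-h)_+^2\big)-h^2&&\forall i\in M,\ P\in\calP_i,\ h\in H.\label{LPC:level}
\end{align}
The size of the LP is polynomial in the input length. Let $(z,F)$ be an optimum solution and let $\lp$ be its value. By Claim~\ref{claim:prefix} and Lemma~\ref{lemma:level}, every assignment of finite cost gives a feasible solution of the same cost. So $\lp$ is at most the optimum cost.

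\medskip
\noindent{\bf Remark}\ \ The configuration LP chooses a distribution $(y_{if})_f$ over sets $f$ of allowed jobs for each machine $i$. It requires $\sum_i\sum_{f\ni j}y_{if}=1$ for each job $j$, and minimizes $\sum_{i,f}y_{if}\cost_i(f)$. Given such a $y$, the values $z_{ij}=\sum_{f\ni j}y_{if}$ and $F_{iP}=\sum_fy_{if}\,p(f\cap P)^2$ are feasible for LP~\eqref{LP} and have the same cost. Thus $\lp$ is at most the value of the configuration LP.

\subsection{Partition of Jobs into Classes and Construction of Slots}

We choose $\beta$ uniformly from $[0,1)$. For $k\in\Z$, let
\[
t_k:=e^{k+\beta}\qquad\text{and}\qquad J_k:=\{j\in J:t_k\le p_j<et_k\}.
\]

Fix a class $J_k$ and a machine $i$. Represent each job $j\in J_k$ with $z_{ij}>0$ by an interval of length $z_{ij}$. Place these intervals side by side in the Smith order of $i$, starting at $0$. For an integer $s\ge1$, \emph{slot} $(i,s)$ is the interval $[s-1,s)$; we keep only the slots that overlap some job. A slot is \emph{full} if it is covered by the intervals of the jobs.

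Let $G_k$ be the bipartite graph between $J_k$ and the slots of all machines. A job and a slot are adjacent if they overlap in positive length, and this length is the value of the edge. The values form a fractional matching in which every job and every full slot is covered to extent exactly $1$.

\subsection{Rounding}

The bipartite matching polytope is integral. So in polynomial time we can write the fractional matching of $G_k$ as a convex combination of polynomially many matchings. Each of them must cover all jobs and all full slots. Algorithm~\ref{alg:main} samples one of them for each class. Any convex combination will do.

\begin{algorithm}[h]
\caption{Randomized rounding}\label{alg:main}
\begin{algorithmic}[1]
\State solve LP~\eqref{LP} and choose $\beta$ uniformly from $[0,1)$
\For{every $k$ with $J_k\ne\emptyset$, independently}
\State write the fractional matching of $G_k$ as a convex combination of matchings
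\State sample a matching from this combination
\State assign each $j\in J_k$ to the machine that owns the slot matched to $j$
\EndFor
\end{algorithmic}
\end{algorithm}

The next lemma lists all the properties of the rounding that the analysis uses.

\begin{lemma}\label{lemma:rounding}
Conditioned on $\beta$, the classes are assigned independently, and the following statements hold.
\begin{enumerate}
\item[(a)] Job $j$ is assigned to machine $i$ with probability $z_{ij}$.
\item[(b)] Let $i\in M$, $P\in\calP_i$, $k\in\Z$ and $\mu=\sum_{j\in P\cap J_k}z_{ij}$. The number of jobs in $P\cap J_k$ assigned to $i$ is always $\lfloor\mu\rfloor$ or $\lceil\mu\rceil$.
\end{enumerate}
\end{lemma}
\begin{proof}
The edges between $j$ and the slots of $i$ have total value $z_{ij}$, which gives (a). For (b), note that the jobs of $P\cap J_k$ occupy the interval $[0,\mu)$. The first $\lfloor\mu\rfloor$ slots of $i$ are full and are adjacent only to these jobs. No slot $(i,s)$ with $s>\lceil\mu\rceil$ is adjacent to any of them.
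\end{proof}

\section{An Upper Bound on the Variance of a Class on Machine $i$}\label{sec:variance}

Fix a machine $i$ and a prefix $P\in\calP_i$. We abbreviate $z_{ij}$ as $z_j$, and let $X_j\in\{0,1\}$ indicate whether $j$ is assigned to $i$. Throughout this section $\beta$ is fixed, and all probabilities are conditioned on it. For every $k$, define
\[
Y_k:=\sum_{j\in P\cap J_k}X_jp_j,\qquad V_k:=\sum_{j\in P\cap J_k}z_jp_j,\qquad Q_k:=\sum_{j\in P\cap J_k}z_jp_j^2.
\]
We first define the error term of our bound.

\begin{definition}\label{def:error}
Let $\theta:=1.14$. For $T>0$ and $0<a\le b$, let
\[
K_T(a,b)=K_T(b,a):=\frac{(b-a)^2}2+a(T-a)_++0.15\,T(b-a)\cdot\one[a\le1.09T].
\]
The \emph{error} of class $k$ is $R_k:=\sum_{j,j'\in P\cap J_k}z_jz_{j'}K_{\theta t_k}(p_j,p_{j'})$. The sum is over ordered pairs and includes $j=j'$.
\end{definition}

The goal of this section is the following lemma.

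\begin{lemma}\label{lemma:variance}
For every $k$ and every $\tau\in[0,\theta t_k]$, we have
$\displaystyle\Var[Y_k\mid\beta]\le Q_k-\tau V_k+\frac{\tau^2}4+R_k$.
\end{lemma}

We shall reduce it to an inequality about two job sizes, which we prove first. Let $g(a):=a(1-a)_+$, and note that $g$ is non-increasing on $[\frac12,\infty)$.

\begin{lemma}\label{lemma:two-sizes}
Let $\ell\ge1$, $0\le r<1$ and $\frac12\le a\le b\le2.4$. Let $\mu^-:=(1-r)\ell$, $\mu^+:=r(\ell+1)$ and
\[
\Phi(a,b):=\mu^+b(1-rb)+\mu^-a\big(1-(1+r)a\big)-\frac14.
\]
Then
\begin{equation}\label{inequ:two-sizes}
\Phi(a,b)\le\mu^-(\mu^-+2\mu^+)\,g(a)+(\mu^+)^2g(b)+0.3\,\mu^-\mu^+(b-a)\cdot\one[a\le1.09].
\end{equation}
\end{lemma}
\begin{proof}
All three terms on the right are non-negative, and $\mu^-+2\mu^+=(1+r)\ell+2r\ge1+3r$.

\medskip\noindent\emph{Case 1: $r\ge\frac12$.}
We have $b(1-rb)\le g(b)+1-r$. For $b\le1$ this holds since $b(1-rb)=b(1-b)+(1-r)b^2$. For $b\ge1$ it holds since $b(1-rb)$ is non-increasing on $[1,\infty)$. Moreover, $\mu^+\ge1$ and $\mu^+(1-r)=r\mu^-+r(1-r)\le r\mu^-+\frac14$. Therefore
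\[
\Phi(a,b)\le(\mu^+)^2g(b)+\mu^-\big(r+a-(1+r)a^2\big)=(\mu^+)^2g(b)+\mu^-(1-a)\big(r+(1+r)a\big).
\]
If $a\ge1$, the last term is non-positive. If $a<1$, it is at most $\mu^-(1+3r)g(a)$, because $r\le2ra$. In both cases \eqref{inequ:two-sizes} follows.

\medskip
For the other two cases, let $s:=\frac12-ra$ and $d:=r(b-a)\ge0$, so that $s-d=\frac12-rb$. The first term of $\Phi$ equals $(\ell+1)\big(\frac14-(s-d)^2\big)$, and the second equals $\ell\big(a(1-a)+s^2-\frac14\big)$. Hence
\begin{equation}\label{equ:Phi}
\Phi(a,b)=\ell a(1-a)+\ell s^2-(\ell+1)(s-d)^2.
\end{equation}

\noindent\emph{Case 2: $r<\frac12$ and $a>1.09$.}
We have
\[
s^2-(s-d)^2=r(b-a)\big(1-r(a+b)\big)\le\frac{b-a}{4(a+b)}\le\frac{2.4-1.09}{4(2.4+1.09)}<0.094<a(a-1).
\]
So $\Phi(a,b)\le0$ by \eqref{equ:Phi}.

\medskip\noindent\emph{Case 3: $r<\frac12$ and $a\le1.09$.}
Here $(1-r)(1+3r)\ge1$, and so $\ell a(1-a)\le\ell g(a)\le\mu^-(\mu^-+2\mu^+)g(a)$. For the rest of \eqref{equ:Phi}, we use $s^2+(\ell+1)d^2\ge2\sqrt{\ell+1}\,sd$ and then $2s\le1-r$:
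\begin{align*}
\ell s^2-(\ell+1)(s-d)^2&=2(\ell+1)sd-s^2-(\ell+1)d^2\le\big(\ell+1-\sqrt{\ell+1}\big)(1-r)d\\
&=\frac{\ell(\ell+1)(1-r)d}{\ell+1+\sqrt{\ell+1}}\le\frac{\mu^-\mu^+(b-a)}{2+\sqrt2}\le0.3\,\mu^-\mu^+(b-a).
\end{align*}
Adding the two bounds gives \eqref{inequ:two-sizes}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:variance}]
We drop the subscript $k$, and all sums are over $P\cap J_k$. Let $\mu:=\sum_jz_j$ and $N:=\sum_jX_j$. If $\mu\le1$, then $N\le1$ by Lemma~\ref{lemma:rounding}(b). So $\Var[Y]=Q-V^2\le Q-\tau V+\tau^2/4$, and we are done since $R\ge0$.

Now assume $\mu>1$. Then $V\ge t\ge\theta t/2$, so $\tau V-\tau^2/4$ is increasing in $\tau$ on $[0,\theta t]$. It thus suffices to treat $\tau=\theta t$. The claimed inequality is homogeneous, and we scale so that $\tau=\theta t=1$. All sizes then lie in $[1/\theta,e/\theta)\subseteq[\frac12,2.4]$.

Write $\mu=\ell+r$ with an integer $\ell\ge1$ and $r\in[0,1)$. Define $\mu^-$, $\mu^+$ and $\Phi$ as in Lemma~\ref{lemma:two-sizes}, and note that $\mu^-+\mu^+=\mu$. Split $z=z^-+z^+$ into two non-negative vectors, where $z^+$ consists of the $\mu^+$ units of mass with the largest sizes; one job may be divided between the two. Let $Q^\pm:=\sum_jz^\pm_jp_j^2$.

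By Lemma~\ref{lemma:rounding}, $N=\ell+1$ with probability $r$, and $N=\ell$ otherwise. The number $\Pr[X_j=1,N=\ell+1]$ is at most $z_j$, and these numbers add up to $r(\ell+1)=\mu^+$. By the Cauchy--Schwarz inequality and the choice of $z^+$,
\[
\E[Y^2]\le\E\Big[N\sum_jX_jp_j^2\Big]=\ell Q+\sum_j\Pr[X_j=1,N=\ell+1]\,p_j^2\le\ell Q+Q^+.
\]
Since $\ell Q+Q^+=\mu Q+Q-rQ^+-(1+r)Q^-$, we obtain
\begin{equation}\label{inequ:two-parts}
\Var[Y]-\Big(Q-V+\frac14\Big)\le\big(\mu Q-V^2\big)+\Big(V-rQ^+-(1+r)Q^--\frac14\Big).
\end{equation}
We have $\mu Q-V^2=\sum_{j,j'}z_jz_{j'}(p_j-p_{j'})^2/2$, which is the contribution of the first term of $K_1$ to $R$. Let $K'(a,b):=K_1(a,b)-(b-a)^2/2$. It remains to bound the last parenthesis of \eqref{inequ:two-parts} by $\sum_{j,j'}z_jz_{j'}K'(p_j,p_{j'})$.

Let $a$ be the size of a job drawn from the distribution $z^-/\mu^-$. Independently, let $b$ be the size of a job drawn from $z^+/\mu^+$; if $\mu^+=0$, let $b$ be the largest size. Then $a\le b$ always, and the last parenthesis of \eqref{inequ:two-parts} equals $\E[\Phi(a,b)]$. As $g$ is non-increasing on the range of sizes, $K'(p_j,p_{j'})\ge g(\min\{p_j,p_{j'}\})\ge g(p_j)$ for all $j,j'$. Expanding $z=z^-+z^+$ therefore gives
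\[
\sum_{j,j'}z_jz_{j'}K'(p_j,p_{j'})\ge\E\Big[(\mu^-)^2g(a)+(\mu^+)^2g(b)+2\mu^-\mu^+K'(a,b)\Big].
\]
The expression in brackets is the right side of \eqref{inequ:two-sizes}. So Lemma~\ref{lemma:two-sizes} completes the proof.
\end{proof}

\section{Analyzing the Approximation Ratio}\label{sec:ratio}

We keep $i$ and $P$ fixed, but now take expectations over $\beta$ as well. Let
\[
Y:=\sum_{j\in P}X_jp_j,\qquad L:=\sum_{j\in P}z_jp_j,\qquad Q:=\sum_{j\in P}z_jp_j^2,\qquad \alpha:=2-\Big(1-\frac1e\Big)\theta=1.27938\ldots
\]
The main lemma of this section compares the two costs of the prefix.

\begin{lemma}\label{lemma:main}
$\E[Y^2]+Q\le\alpha\,(F_{iP}+Q)$.
\end{lemma}

Multiply this inequality by $\lambda_{iP}/2$ and sum over $i$ and $P$. By Claim~\ref{claim:prefix} and Lemma~\ref{lemma:rounding}(a), the left side becomes the expected cost of Algorithm~\ref{alg:main}. The right side becomes $\alpha\cdot\lp$. We prove the lemma in Sections~\ref{sec:error}--\ref{sec:combine}, and finish the proof of Theorem~\ref{thm:main} in Section~\ref{sec:derand}.

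Since $\ln t_k$ is uniform on $[k,k+1)$, every measurable function $\psi\ge0$ satisfies
\begin{equation}\label{equ:shift}
\E\Big[\sum_{k\in\Z}\psi(t_k)\Big]=\int_0^\infty\psi(t)\,\frac{dt}t.
\end{equation}
This identity remains true if all $t_k$ are multiplied by a positive constant that does not depend on $\beta$.

\subsection{Averaging the Error Term}\label{sec:error}

\begin{lemma}\label{lemma:error}
$\E\big[\sum_kR_k\big]\le0.059L^2$.
\end{lemma}

The proof uses two linear upper bounds on the function
\[
\gamma(u):=(1-u)(\cosh u-1)+0.0244\,(1-e^{-u}).
\]

\begin{claim}\label{claim:tent}
For every $u\in[0,1]$, we have $\gamma(u)\le\min\{0.148u,\ 0.2-0.148u\}$.
\end{claim}
\begin{proof}
The power series of $\cosh$ has non-negative coefficients, and $\cosh1-\frac32<\frac1{23}$. So $\cosh u-1\le u^2/2+u^4/23$ on $[0,1]$. Also $1-e^{-u}\le u-u^2/2+u^3/6$. Hence $\gamma(u)\le u\,q(u)$, where
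\[
q(u):=(1-u)\Big(\frac u2+\frac{u^3}{23}\Big)+0.0244\Big(1-\frac u2+\frac{u^2}6\Big).
\]
We have $q(\frac12)<0.1471$, $|q'(\frac12)|<0.003$ and $q''(u)=-1+\frac{6u-12u^2}{23}+\frac{0.0244}3<-0.9$. Taylor's formula at $\frac12$ gives $q(u)<0.1471+0.003^2/1.8<0.148$. This proves the first bound.

For $u\le\frac23$ the second bound follows from the first, since $0.296\cdot\frac23<0.2$. On $[\frac23,1]$ the function $\gamma(u)+0.148u$ is concave, since $\gamma''(u)\le(1-u)\cosh u-2\sinh u\le\frac13\cosh1-\frac43<0$. At $u=0.8$ its value is $0.19932\ldots$ and its derivative is $-0.00085\ldots$. Its tangent at this point stays below $0.2$ on $[\frac23,1]$, and hence so does the function.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:error}]
Two sizes $a\le b$ both belong to class $k$ exactly when $b/e<t_k\le a$. Let $v_j:=z_jp_j$, so that $\sum_{j\in P}v_j=L$. By \eqref{equ:shift},
\[
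\E\Big[\sum_kR_k\Big]=\sum_{j,j'\in P}v_jv_{j'}\bar K(p_j,p_{j'}),
\]
where $\bar K$ is symmetric, $\bar K(a,b)=0$ for $b\ge ea$, and
\[
\bar K(a,b)=\int_{b/e}^a\frac{K_{\theta t}(a,b)}{ab}\,\frac{dt}t\qquad\text{for }a\le b<ea.
\]
In the last case, let $u:=\ln(b/a)\in[0,1)$ and substitute $y:=\theta t/a\in(\theta e^{u-1},\theta]$. The integrand becomes
\[
\frac{K_{\theta t}(a,b)}{ab}=(\cosh u-1)+e^{-u}(y-1)_++0.15\,(1-e^{-u})\,y\cdot\one\Big[y\ge\frac1{1.09}\Big].
\]
We integrate against $dy/y$, extending the range to $(0,\theta]$ for the last two terms:
\begin{align*}
\bar K(a,b)&\le(1-u)(\cosh u-1)+(\theta-1-\ln\theta)\,e^{-u}+0.15\Big(\theta-\frac1{1.09}\Big)(1-e^{-u})\\
&\le(1-u)(\cosh u-1)+0.009\,e^{-u}+0.0334\,(1-e^{-u})\ =\ 0.009+\gamma(u).
\end{align*}

We now define a random $2$-coloring of the sizes, which is used only in this proof. Let $\omega:=0.1/0.148$, choose $\xi$ uniformly from $[0,\omega)$, and color a size $p$ by the parity of $\lfloor(\xi+\ln p)/\omega\rfloor$. Since $u<1<2\omega$, the sizes $a$ and $b$ get different colors with probability $\min\{u/\omega,\,2-u/\omega\}$. By Claim~\ref{claim:tent},
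\[
\bar K(a,b)\le0.009+0.1\cdot\Pr[a\text{ and }b\text{ get different colors}].
\]
This also holds when $b\ge ea$, as the left side is then $0$.

For a fixed coloring, let $L'$ be the sum of $v_j$ over the jobs of the first color. The sum of $v_jv_{j'}$ over ordered pairs with different colors is $2L'(L-L')\le L^2/2$. Hence $\E[\sum_kR_k]\le0.009L^2+0.05L^2$.
\end{proof}

\subsection{Choosing the Parameter $\tau$}\label{sec:tau}

We let the parameter $\tau$ of Lemma~\ref{lemma:variance} depend on the lower end $t$ of the class. Let $B:=\alpha-\theta=0.13938\ldots$, and define
\[
\tau(t):=\begin{cases}\theta t&\text{if }0<t\le1,\\ (\alpha/t-Bt)_+&\text{if }t\ge1.\end{cases}
\]
The function is continuous, and it is non-increasing for $t\ge1$. So $0\le\tau(t)\le\theta t$ for all $t>0$.

\begin{lemma}\label{lemma:tau}
The function $\tau$ has the following properties.
\begin{enumerate}
\item[(a)] For every $p>0$, we have $\displaystyle S(p):=\int_{p/e}^p\tau(t)\,\frac{dt}t\ \ge\ (2-\alpha)p-\alpha\,\frac{(p-1)_+^2}p$.
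\item[(b)] $\displaystyle\int_0^\infty\frac{\tau(t)^2}4\,\frac{dt}t\le0.2078\,\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p\le1$ we have $S(p)=(1-1/e)\theta p=(2-\alpha)p$, so (a) holds with equality. For $p\ge1$,
\[
S'(p)=\frac{\tau(p)-\tau(p/e)}p\ge\frac\alpha{p^2}-B-\frac\theta e=(2-\alpha)-\alpha\Big(1-\frac1{p^2}\Big).
\]
The last expression is the derivative of the right side of (a). This proves (a).

For (b), note that $\tau(t)=0$ for $t\ge\sqrt{\alpha/B}$. Using $\theta=\alpha-B$, we get
\begin{align*}
\int_0^\infty\tau(t)^2\,\frac{dt}t&=\frac{\theta^2}2+\int_1^{\sqrt{\alpha/B}}\Big(\frac{\alpha^2}{t^2}-2\alpha B+B^2t^2\Big)\frac{dt}t\\
&=\frac{\theta^2}2+\frac{\alpha^2-B^2}2-\alpha B\ln\frac\alpha B\ =\ \alpha\Big(\theta-B\ln\frac\alpha B\Big).
\end{align*}
Here $\ln(\alpha/B)=2.2169\ldots$, so $B\ln(\alpha/B)>0.3088$. Finally, $(1.14-0.3088)/4=0.2078$.
\end{proof}

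\subsection{Proof of Lemma~\ref{lemma:main}}\label{sec:combine}

For every $\beta$ we have $\E[Y\mid\beta]=L$, and $Y=\sum_kY_k$ is a sum of conditionally independent terms. Hence
\begin{equation}\label{equ:second-moment}
\E[Y^2]=L^2+\E\Big[\sum_k\Var[Y_k\mid\beta]\Big].
\end{equation}

First suppose $L<p_{\min}/4$. Then $\sum_{j\in P}z_j<1$, so at most one job of each set $P\cap J_k$ is assigned to $i$, and $\Var[Y_k\mid\beta]\le Q_k$. Also $L^2\le Lp_{\min}/4\le Q/4$. Constraint~\eqref{LPC:level} with $h=0$ says $F_{iP}\ge Q$. Therefore $\E[Y^2]+Q\le\frac94Q\le\frac98(F_{iP}+Q)$.

Now suppose $L\ge p_{\min}/4$. Since $p_{\min}/5\le L/1.2\le p(J)$, there is a positive $h\in H$ with $1.2\le L/h\le1.212$. This $h$ does not depend on $\beta$. We divide all sizes and all $t_k$ by $h$, and $F_{iP}$ by $h^2$. After this scaling, $L\in[1.2,1.212]$, and constraint~\eqref{LPC:level} for this level reads
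\begin{equation}\label{inequ:D}
D:=\sum_{j\in P}z_j(p_j-1)_+^2\ \le\ F_{iP}-2L+1.
\end{equation}

Job $j$ is in class $k$ exactly when $p_j/e<t_k\le p_j$. So \eqref{equ:shift} and Lemma~\ref{lemma:tau} give
\[
\E\Big[\sum_k\tau(t_k)V_k\Big]=\sum_{j\in P}z_jp_jS(p_j)\ge(2-\alpha)Q-\alpha D,\qquad \E\Big[\sum_k\frac{\tau(t_k)^2}4\Big]\le0.2078\,\alpha.
\]
We apply Lemma~\ref{lemma:variance} with $\tau=\tau(t_k)$ to each term of \eqref{equ:second-moment}. Using the two bounds above, Lemma~\ref{lemma:error}, and then \eqref{inequ:D}, we obtain
\begin{align*}
\E[Y^2]+Q&\le L^2+2Q-\big((2-\alpha)Q-\alpha D\big)+0.2078\,\alpha+0.059L^2\\
&\le\alpha(F_{iP}+Q)+\Big(1.059L^2-\alpha(2L-1.2078)\Big).
\end{align*}
The last parenthesis is convex in $L$, so it suffices to check that it is negative at $L=1.2$ and $L=1.212$. As $\alpha>1.2793$, we have
\[
1.059\cdot1.2^2<1.5250<1.1922\,\alpha\qquad\text{and}\qquad1.059\cdot1.212^2<1.5557<1.2162\,\alpha.
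\]
This proves Lemma~\ref{lemma:main}.\qed

\subsection{Derandomization}\label{sec:derand}

We have shown that the expected cost of Algorithm~\ref{alg:main} is at most $\alpha\cdot\lp$. It remains to make its two kinds of random choices deterministically.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that a partition of the jobs into classes is given. The matchings of the classes are independent, and each is drawn from an explicit list of polynomial length. The cost \eqref{equ:cost} is a sum of terms that each involve at most two jobs. So we can compute its expectation in polynomial time, also after the matchings of some classes have been fixed. Fixing the classes one at a time by the method of conditional expectations gives an assignment whose cost is at most the expected cost for this partition.

To find a good partition, let $\Delta:=10^4n$. Call $\beta$ \emph{safe} if, for every job $j$, the number $\ln p_j-\beta$ is at distance at least $2/\Delta$ from $\Z$. A random $\beta$ is safe with probability at least $1-4n/\Delta=0.9996$. Since costs are non-negative, some safe $\beta$ has conditional expected cost at most $\alpha\cdot\lp/0.9996\le1.28\cdot\lp$.

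Compute rational numbers $\pi_j$ with $|\pi_j-\ln p_j|<1/\Delta$. For each $\beta'\in\{0,\frac1\Delta,\dots,\frac{\Delta-1}\Delta\}$, put job $j$ into class $\lfloor\pi_j-\beta'\rfloor$, and apply the procedure of the first paragraph. Output the cheapest assignment found. Some $\beta'$ is within distance $1/\Delta$ of the safe $\beta$ above, and it produces the same partition as $\beta$. So the output costs at most $1.28\cdot\lp$, which is at most $1.28$ times the optimum.
\end{proof}

\section{Discussions}\label{sec:discuss}

We showed that one bipartite matching per job class gives a $1.28$-approximation, although the matching may create positive correlations. We do not claim that the analysis is tight. It charges the error $R_k$ to every class, including those with $\sum_{j\in P\cap J_k}z_j\le1$, for which the proof of Lemma~\ref{lemma:variance} does not need it. It also bounds the error and the other terms separately, each by its own worst case. Determining the true ratio of the algorithm, and the best width of the classes, is open.

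Two further questions remain. The first is whether the ratio $\frac{1+\sqrt2}2\approx1.207$, known for uniform Smith ratios \cite{KST17}, can be reached for the problem studied here. The second concerns the model in which both sizes and weights depend on the machine. Like the algorithm of \cite{Li25}, ours needs a partition of the jobs that is common to all machines, and so it does not apply to that model.

\end{document}
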